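# Littlestone dimension is almost linear in threshold dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hodges proved in 1981 that a class of threshold dimension $k$ has Littlestone dimension less than $2^{k+2}$. Whether this exponential dependence is necessary has remained open. We prove that the Littlestone dimension is at most $k^{1+o(1)}$, which is optimal up to the $o(1)$. As consequences, the Erdős–Hajnal exponent of graphs of threshold dimension $k$ is $k^{-1+o(1)}$, and the optimal base in the exponential bound between Littlestone dimension and its dual is $2$.

## 1. Introduction

Let $\mathcal H\subseteq\{0,1\}^{\mathcal X}$. The *Littlestone dimension* $\operatorname{Ldim}(\mathcal H)$ is the largest depth of a complete binary tree, with internal nodes labeled by points of $\mathcal X$, all of whose branches are realized by members of $\mathcal H$. It is the optimal mistake bound in online learning [Li] and an instance of Shelah's 2-rank [Sh].

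The *threshold dimension* $\operatorname{tdim}(\mathcal H)$ is the largest $k$ for which there are $h_1,\dots,h_k\in\mathcal H$ and $x_1,\dots,x_k\in\mathcal X$ with $h_a(x_c)=1$ if and only if $c\le a$. It measures the order property, or the largest half graph.

**Previous results.** Shelah [Sh] showed that the two dimensions are finite together. Hodges [Ho] (see also [ALMM]) proved that, for $k=\operatorname{tdim}(\mathcal H)\ge1$,
$$\lfloor\log_2 k\rfloor\le \operatorname{Ldim}(\mathcal H)<2^{k+2}-2 .$$
Thresholds attain the lower bound. Malliaris and Moran list the sharpness of Hodges' bounds as an open problem [MM, §7, Problem 2]. To my knowledge, no upper bound of the form $2^{o(k)}$ was known, and recent work [CT, HL] still quotes Hodges' bound.

Hatami and Lalov [HL] recently settled a neighboring problem. They proved $\operatorname{Ldim}(\mathcal H)\le\frac32\, 9^{\operatorname{Ldim}(\mathcal H^*)}$, where $\mathcal H^*$ is the dual class. This does not improve the bound in terms of $k$.

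**New results.** All logarithms are in base 2.

**Theorem 1.** *There is an absolute constant $C$ such that, for $k\ge4$, every class with $\operatorname{tdim}(\mathcal H)\le k$ satisfies*
$$\operatorname{Ldim}(\mathcal H)\le k\cdot 2^{C(\log k)^{2/3}(\log\log k)^{1/3}}=k^{1+o(1)} .$$

The class of all functions on $k$ points has both dimensions equal to $k$, so the exponent $1$ is optimal. Whether the factor $k^{o(1)}$ can be replaced by a constant remains open.

On the way we prove a bound that is already polynomial, since $\operatorname{VC}\le\operatorname{tdim}$. It is stronger than Theorem 1 when the VC dimension is small.

**Theorem 2.** *If $\mathcal H$ has VC dimension $v\ge1$ and threshold dimension $k$, then $\operatorname{Ldim}(\mathcal H)=O(vk\log(2k))$.*

Section 5 gives consequences for duality and for stable graphs.

**Method.** The starting point is the idea of [HL]. They split the domain into the two fibers of a hypothesis and control the *sum* of the complexities of the fibers, where Hodges keeps only the larger one. Their dichotomy lemma says that either both fibers are large, or a threshold sequence can be extended cheaply.

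We apply this idea to two hypotheses $f,g$ at once. The fibers of $g$ split the tree of a cluster around $f$, and vice versa. One cluster can be placed before the other in two ways, and the two orders use complementary fibers. One of them therefore preserves the total complexity up to the additive cost of clustering. This proves Theorem 2. For Theorem 1 we amortize the cost of clustering.

The clustering uses $\varepsilon$-nets [HW], as in regularity lemmas for bounded VC dimension [AFN, LS]. Apart from elementary probability, the two theorems use only the **Sauer–Shelah lemma** [Sa]: a family of more than $\sum_{a\le r}\binom Na$ binary patterns on $N$ coordinates shatters $r+1$ coordinates. This sum is at most $(N+1)^r$, and it is at most $2^{0.82N}$ when $r\le N/4$.

## 2. Weights and ladders

Fix a shattered tree of depth $d=2^\lambda$. Throughout, $\lambda$ is an integer larger than a suitable absolute constant. Numerical inequalities use this without comment.

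A *node* is a string in $\{0,1\}^{<d}$, and a *leaf* is a string in $\{0,1\}^d$. For each leaf $h$ fix a hypothesis realizing it, and let $h(x)$ be the value of that hypothesis at the label of the node $x$. The *path* of $h$ is its set of proper prefixes. If $x$ is on this path, then $h(x)$ is the bit of $h$ following $x$.

### Weights

Let $A$ be a nonempty set of leaves. Put $s(A)=\log|A|\le d$, and let $A_z$ be the set of leaves of $A$ extending the string $z$. The set $\operatorname{br}(A)$ of *branch nodes* consists of the nodes $x$ for which both $A_{x0}$ and $A_{x1}$ are nonempty.

A leaf $h\in A$ *pays* $\log(|A_x|/|A_{xh(x)}|)$ at each node $x$ of its path. For a set $P$ of nodes, let $c_A(h,P)$ be the total that $h$ pays on $P$, and define
$$w_A(P)=\frac1{|A|}\sum_{h\in A}c_A(h,P).$$
Every leaf pays exactly $s(A)$ in total, and it pays only at branch nodes. Thus $w_A$ is a measure on $\operatorname{br}(A)$ of total mass $s(A)$.

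The *rank* of $P$ is
$$\operatorname{rk}_A(P)=\max\{s(A'):\ \emptyset\ne A'\subseteq A,\ \operatorname{br}(A')\subseteq P\}.$$
It is monotone in both $A$ and $P$. For $t\ge0$, the *$t$-truncation* of $P$ in $A$ is the set of $x\in P\cap\operatorname{br}(A)$ such that the leaves of $A_x$ pay at most $t$ on the proper prefixes of $x$ that lie in $P$.

**Lemma 3.**

(a) *If $\emptyset\neq G\subseteq A$ and $c_A(h,P^c)\le t$ for all $h\in G$, then some $A'\subseteq G$ has $\operatorname{br}(A')\subseteq P$ and $|A'|\ge2^{-t}|G|$.*

(b) *Some $A'\subseteq A$ has $\operatorname{br}(A')\subseteq P$ and $s(A')\ge w_A(P)$. That is, $w_A(P)\le\operatorname{rk}_A(P)$.*

(c) *The $t$-truncation of $P$ has rank at most $t+\lambda+1$.*

*Proof.* Independently at each branch node $x\notin P$, keep just one child, choosing $xb$ with probability $|A_{xb}|/|A_x|$. The surviving leaves branch only in $P$, and $h$ survives with probability $2^{-c_A(h,P^c)}$. Taking expectations proves (a). By convexity, the expected number of survivors in $A$ is at least $|A|2^{-w_A(P^c)}=2^{w_A(P)}$. This proves (b).

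For (c), let $A'\subseteq A$ branch only in the truncation. Walk randomly from the root to a leaf of $A'$, using the probabilities $|A_{xb}|/|A_x|$ at the branch nodes of $A'$. Each of these nodes is visited with probability at least $2^{-t}$, and the walk visits $d$ nodes. Hence $|A'|-1=|\operatorname{br}(A')|\le d2^t$. ∎

### Ladders

A *rung on $A$* is a pair $(h,x)$ with $h\in A$ and $x\in\operatorname{br}(A)$. The node need not lie on the path of $h$. For $b\in\{0,1\}$, write
$$(h,x)\prec_b(h',x')\quad\text{if}\quad h'(x)=b\ \text{ and }\ h(x')=1-b .$$
Thus $\prec_0$ is the reverse of $\prec_1$. A *ladder* is a sequence of rungs in which each rung is $\prec_1$ every later one. Let $\ell(Y)$ be the largest length of a ladder in a set $Y$ of rungs.

Write $Y\prec_bY'$ if the relation holds for all pairs in $Y\times Y'$. Call $Y$ and $Y'$ *stackable* if this holds for some $b$. We use the following facts.

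- Every subsequence of a ladder is a ladder.
- If $Y$ and $Y'$ are stackable, then $\ell(Y\cup Y')\ge\ell(Y)+\ell(Y')$.
- If $G\subseteq A$ shatters $X\subseteq\operatorname{br}(A)$, there is a ladder of length $|X|$ with leaves in $G$ and nodes in $X$.
- Every ladder has length at most $2\operatorname{tdim}(\mathcal H)+1$. Indeed, in a ladder $(h_a,x_a)_a$ we have $h_{2a}(x_{2c-1})=1$ if and only if $c\le a$.

**Lemma 4 (one rung).** *Let $C\subseteq A$, $g\in A$, and $q=w_C(g^{-1}(1-b))\ge1$. There are a rung on $A$ and a set $A'\subsetneq A$ with $s(A')\ge q-\lambda-1$ such that this rung is $\prec_b$ every rung on $A'$.*

*Proof.* By Lemma 3(b), choose $D\subseteq C$ with $|D|\ge2^q$ and $\operatorname{br}(D)\subseteq g^{-1}(1-b)$. One leaf of $D$ takes direction $1-b$ at every branch node of $D$ on its path. Every other leaf of $D$ departs from this path in direction $b$. So some $x\in\operatorname{br}(D)$ has $|D_{xb}|\ge(|D|-1)/d\ge|D|/(2d)$. Take the rung $(g,x)$ and $A'=D_{xb}$. ∎

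## 3. A dichotomy for two hypotheses

In this section fix $A$ with $|A|\ge2$. Let $\pi(g)$ be the set of nodes of $\operatorname{br}(A)$ on the path of $g$.

Put $\Gamma=24\lambda$. Let $n=n(A)$ be the largest size of a set $X\subseteq\operatorname{br}(A)$ such that each of the $2^{|X|}$ patterns on $X$ is taken by at least $2^{-\Gamma|X|}|A|$ leaves of $A$. In particular, such an $X$ is shattered by $A$. Put
$$L=L(A)=6\Gamma(n+1)=144\lambda(n+1).$$
For $B\subseteq A$ and a set $Z$ of nodes, the *$Z$-cells* of $B$ are the classes of leaves of $B$ with the same values on $Z$.

**Lemma 5.** *Suppose $|B|\ge2^{-\Gamma(n+1)}|A|$, $Z\subseteq\operatorname{br}(A)$, and $|Z|<d^{12}$. Then at most $|B|/100$ leaves lie in $Z$-cells of $B$ of size less than $2^{-L}|A|$.*

*Proof.* For an integer $r\ge n$, at most $d^{12r}=2^{\Gamma r/2}$ cells of $A$ have size at least $2^{-\Gamma(r+1)}|A|$. Otherwise their patterns would shatter $r+1$ nodes, contradicting the definition of $n$. Therefore the cells of $A$ smaller than $2^{-4\Gamma(n+1)}|A|$ have total size at most
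$$\sum_{r\ge4(n+1)}2^{\Gamma r/2}2^{-\Gamma r}|A|\le2\cdot2^{-2\Gamma(n+1)}|A|.$$
There are at most $2^{4\Gamma(n+1)}$ other cells of $A$. So the leaves in question number at most $3\cdot2^{-2\Gamma(n+1)}|A|\le|B|/100$. ∎

Call $Z\subseteq\operatorname{br}(A)$ a *net for $B$* if any two leaves of $B$ that agree on $Z$ also agree on $\pi(g)$ for all but a $d^{-8}$ fraction of $g\in B$. Enlarging a net gives a net.

There is always a net of size at most $2d^{10}$. Take the union of $\pi(g)$ over $2d^9$ independent uniform leaves $g\in B$. By a union bound over pairs of leaves, this fails with probability at most $4^de^{-2d}<1$.

For the rest of the section, let $B$ and $Z$ satisfy the hypotheses of Lemma 5, with $Z$ a net for $B$. Let $C_f$ be the $Z$-cell of $B$ containing $f$, and put
$$\alpha_b(f,g)=w_{C_f}(g^{-1}(b)).$$
The weights of the two fibers add up exactly: $\alpha_0(f,g)+\alpha_1(f,g)=s(C_f)$.

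Call $(f,g)\in B^2$ *typical* if the following conditions hold. They are symmetric in $f$ and $g$.

- **(T1)** $s(C_f),\,s(C_g)\ge s(A)-L$.
- **(T2)** All but a $d^{-7}$ fraction of the pairs $(f',g')\in C_f\times C_g$ are *faithful*, meaning that $f'=f$ on $\pi(g')$ and $g'=g$ on $\pi(f')$.
- **(T3)** For both $b$, $c_{C_g}(g,f^{-1}(b))\le100\,\alpha_b(g,f)$, and the same holds with $f$ and $g$ exchanged.

**At least $9/10$ of all pairs are typical.** For a uniform pair, (T1) fails with probability at most $2/100$ by Lemma 5. The expected fraction of unfaithful pairs is at most $2d^{-8}$ by the net property, so (T2) fails with probability at most $2/d$. Given $f$ and $C_g$, the leaf $g$ is uniform in $C_g$. So each of the four inequalities in (T3) fails with probability at most $1/100$, by Markov's inequality.

Say that $A$ has a *$(p,q)$-split* if there is $A_0\subsetneq A$ with $s(A_0)\ge p$ and the following property. For every set $Y$ of at most $d$ rungs on $A_0$, there is $A_1\subsetneq A$ with $s(A_1)\ge q$ such that $Y$ is stackable with the set of all rungs on $A_1$.

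**Lemma 6.** *Let $(f,g)$ be typical. Suppose that*

- *$c_{C_f}(f',g^{-1}(b))\ge p$ for at least a $d^{-2}$ fraction of $f'\in C_f$, and*
- *$c_{C_g}(g',f^{-1}(1-b))\ge q$ for at least a $d^{-2}$ fraction of $g'\in C_g$.*

*Then $A$ has a $(p-3\lambda,q-3\lambda)$-split. The first hypothesis always holds with $p=\alpha_b(f,g)-1$, and the second with $q=\alpha_{1-b}(g,f)-1$.*

*Proof.* The last sentence holds because a variable in $[0,d]$ is at least its mean minus $1$ with probability at least $1/d$.

Let $G_0\subseteq C_f$ and $G_1\subseteq C_g$ be the sets in the two hypotheses. By (T2), at most a $d^{-3}$ fraction of $G_0\times G_1$ is unfaithful. So at least half of the leaves of $G_0$ form unfaithful pairs with at most a $2d^{-3}$ fraction of $G_1$. By Lemma 3(a), these leaves contain a set $A_0$ with $\operatorname{br}(A_0)\subseteq g^{-1}(b)$ and $|A_0|\ge2^p/(2d^2)$.

Let $Y$ be a set of at most $d$ rungs on $A_0$. For each $(h,x)\in Y$, mark $h$ and one leaf of $A_0$ extending $x$. Delete from $G_1$ every leaf that forms an unfaithful pair with a marked leaf. This deletes at most a $4d^{-2}$ fraction of $G_1$. By Lemma 3(a), the remainder contains a set $A_1$ with $\operatorname{br}(A_1)\subseteq f^{-1}(1-b)$ and $|A_1|\ge2^q/(2d^2)$.

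Let $(h,x)\in Y$ and let $(h',x')$ be a rung on $A_1$. The node $x$ is on the path of a marked leaf, so $h'(x)=g(x)=b$. The leaf $h$ is marked and $x'$ is on the path of a leaf of $A_1$, so $h(x')=f(x')=1-b$. Thus $(h,x)\prec_b(h',x')$.

Finally, $p,q\le s(A)$. We can therefore shrink $A_0$ (before $Y$ is chosen) and $A_1$ to proper subsets of $A$ of the required sizes. ∎

**Lemma 7 (dichotomy).** *Let $(f,g)$ be typical and $t\ge1$. At least one of the following holds.*

(a) *$A$ has a $(p,q)$-split with $p,q\ge t$ and $p+q\ge s(A)-2L$.*

(b) *For some $b$, both $\alpha_b(f,g)$ and $\alpha_b(g,f)$ are at most $t+2L$.*

*Proof.* By symmetry, assume $\alpha_1(f,g)\ge\alpha_1(g,f)$. Put $p'=\alpha_1(f,g)$ and $q'=\alpha_0(g,f)$. Then
$$p'+q'\ \ge\ \alpha_1(g,f)+\alpha_0(g,f)\ =\ s(C_g)\ \ge\ s(A)-L .$$
If $p',q'\ge t+L$, Lemma 6 gives (a), since $L\ge6\lambda+2$. If $p'<t+L$, then (b) holds with $b=1$. If $q'<t+L$, then (b) holds with $b=0$, because $\alpha_0(f,g)\le s(A)-p'\le q'+L$. ∎

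**Proof of Theorem 2.** Put $L_0=144\lambda(v+1)$, so that $L(A)\le L_0$ for every $A$. We show by induction on $|A|\ge2$ that there is a ladder on $A$ of length at least $(s(A)+2L_0)/(10L_0)$.

If $s(A)\le8L_0$, one rung suffices. Otherwise take $B=A$, a net of size at most $2d^{10}$, and a typical pair. Apply Lemma 7 with $t=1$.

In case (a), take the ladder on $A_0$ given by induction, shortened to $d$ rungs if necessary. Stack it with the ladder on the resulting $A_1$. The total length is at least
$$\frac{p+q+4L_0}{10L_0}\ge\frac{s(A)+2L_0}{10L_0}.$$

In case (b), $\alpha_{1-b}(f,g)\ge s(A)-3L_0-1$. Lemma 4 gives $A'\subsetneq A$ with $s(A')\ge s(A)-4L_0$, and a rung that extends any ladder on $A'$. This completes the induction.

Taking $A$ to be the set of all leaves gives $d\le1440\lambda(v+1)(2k+1)$. This holds for every sufficiently large power of two $d\le\operatorname{Ldim}(\mathcal H)$. Since $v\le k$, the theorem follows. ∎

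## 4. Proof of Theorem 1

The preceding proof spends about $L$ per rung, which is wasteful when one side of the split is small. In that case we will keep many cells on the large side and pay for clustering only once in many steps. The nodes available to the small side then depend on a leaf of the large side that has not yet been chosen. We therefore prove a stronger statement, in which the set of available nodes is random.

Let $S$ be a random set of nodes on a finite probability space, and let $\theta>0$. Let $Y[S]$ be the set of rungs of $Y$ whose nodes lie in $S$. For a nonrandom set $Y$ of rungs, put
$$\operatorname{val}(Y)=\theta^{-1}\,\mathbb E\,\ell(Y[S]).$$
Say that $Y$ *certifies $q$ at rate $\rho$* if
$$\rho\operatorname{val}(Y)\ge\max(q,|Y|).$$
The empty set certifies every $q\le0$. At a fixed rate we have two further facts.

- **(C1)** If stackable sets certify $q$ and $q'$, their union certifies $q+q'$.
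- **(C2)** If $Y$ certifies $q>0$, so does a subset of size at most $\lceil q\rceil$.

For (C2), suppose $|Y|>\lceil q\rceil$ and take a uniformly random subset of size $\lceil q\rceil$. Its expected value is at least $\lceil q\rceil\operatorname{val}(Y)/|Y|\ge\lceil q\rceil/\rho$.

Define $K$, $J$ and the rates $\rho_{i,j}$ by
$$\log K=\lambda^{1/3}(\log\lambda)^{2/3},\qquad \log J=\lambda^{2/3}(\log\lambda)^{1/3},\qquad \rho_{i,j}=J\lambda^3\cdot\lambda^{7i}\cdot(K\lambda^7)^j .$$
We use integers $0\le i\le\lceil\lambda/\log K\rceil$ and $0\le j\le\lceil\lambda/\log J\rceil$. In this range,
$$\log\rho_{i,j}=O\big(\lambda^{2/3}(\log\lambda)^{1/3}\big),\qquad\text{so}\qquad\rho_{i,j}\le\sqrt d. \tag{1}$$

**Proposition 8.** *Suppose that $s(A)\le J^j$, that $\operatorname{rk}_A(S)\le K^i$ always, and that $\Pr(x\in S)\ge\theta$ for every $x\in\operatorname{br}(A)$. Then some set of rungs on $A$ certifies $s(A)$ at rate $\rho_{i,j}$.*

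**Deduction of Theorem 1.** Let $A$ be the set of all leaves, $S$ the set of all nodes, $\theta=1$, and $i,j$ maximal. The proposition gives a ladder of length at least $d/\rho_{i,j}$, so $d\le(2k+1)\rho_{i,j}$. By (1), $\lambda\le2\log(2k+1)$. Substituting this into (1) gives the claimed bound for every sufficiently large power of two $d\le\operatorname{Ldim}(\mathcal H)$. Enlarging $C$ gives it for $\operatorname{Ldim}(\mathcal H)$. ∎

The rest of this section proves Proposition 8 by induction on $i+j$. Put
$$s=s(A),\qquad U=K^i,\qquad m=\frac{s}{10J},\qquad\Lambda=K\lambda^4 .$$

### Step 1. Easy cases

By deleting nodes from $S$ with independent randomness, we may assume that $\Pr(x\in S)=\theta$ for all $x\in\operatorname{br}(A)$. A ladder of length $r$ on $A$ then has value $r$.

If $s\le J\lambda^3$, one rung suffices, or the empty set if $s=0$. If $A$ shatters at least $s/(J\lambda^2)$ of its branch nodes, the corresponding ladder suffices. Assume neither happens. Then
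$$j\ge1,\qquad m\ge\lambda^3/10,\qquad L(F)\le m/100\ \text{ for all }F\subseteq A\text{ with }|F|\ge2. \tag{2}$$

### Step 2. Removing events on which $S$ concentrates

A *dense spot* for $S$ is a pair $(D,\mathcal E)$, consisting of a set $D\subseteq A$ with $1\le s(D)\le10m$ and an event $\mathcal E$, such that
$$\Pr(\mathcal E\text{ and }x\in S)\ge\frac{\theta}{\lambda^2}\ \text{ for all }x\in\operatorname{br}(D),\qquad \Pr(\mathcal E)\le\frac{\Lambda\theta\, s(D)}U .$$
Greedily choose dense spots $(D_a,\mathcal E_a)$ with pairwise disjoint events. Stop when $\sum_a s(D_a)\ge s/(2\Lambda)$, or when no further choice exists.

Suppose the sum reaches $s/(2\Lambda)$. Each $D_a$ has $s(D_a)\le J^{j-1}$. Apply the induction hypothesis for $(i,j-1)$ to $D_a$, with parameter $\theta/\lambda^2$ and the random set that equals $S$ on $\mathcal E_a$ and is empty otherwise. Let $Y_a$ be the resulting set of rungs, and put $Y=\bigcup_aY_a$. Since the events are disjoint,
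$$\lambda^2\rho_{i,j-1}\operatorname{val}(Y)\ge\sum_a\max(s(D_a),|Y_a|)\ge\frac{\max(s,|Y|)}{2\Lambda}.$$
As $2\Lambda\lambda^2\le K\lambda^7$, the proposition follows in this case.

Otherwise the chosen events have total probability at most $\theta s/(2U)$. Let $S^\circ$ be empty on these events and equal to $S$ elsewhere. **There is no dense spot for $S^\circ$**, since removing the chosen events from its event would give a further choice for $S$.

By Lemma 3(b), $w_A(S)\le U$ always. Hence $\mathbb E\,w_A(S^\circ)\ge\theta s/2$, and the nodes with $\Pr(x\in S^\circ)\ge\theta/4$ have $w_A$-weight at least $s/4$. By Lemma 3(b), there is $A^\circ\subseteq A$ with
$$s(A^\circ)\ge s/4,\qquad \theta/4\le\Pr(x\in S^\circ)\le\theta\quad\text{for all }x\in\operatorname{br}(A^\circ). \tag{3}$$

We also have $U>\Lambda$, and in particular $i\ge1$. Otherwise two leaves of $A^\circ$ branching at a node $x$, together with the event $\{x\in S^\circ\}$, would form a dense spot for $S^\circ$.

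**From now on, values are computed with $S^\circ$ and $\theta$.** By (3), a ladder of length $r$ on $A^\circ$ has value at least $r/4$, and every set $Y$ of rungs on $A^\circ$ has value at most $|Y|$. Put $\rho'=\rho_{i-1,j}$.

### Step 3. Lowering the rank

**Lemma 9.** *Let $C\subseteq A^\circ$ and $R\subseteq\operatorname{br}(C)$, with $\operatorname{rk}_C(R)\le10m$. There is a set $S'\subseteq S^\circ\cap R$, determined by $S^\circ$, such that $\operatorname{rk}_C(S')\le K^{i-1}$ always and $\mathbb E\,w_C(S')\ge\theta\, w_C(R)/16$.*

*Proof.* Let $I$ be a dyadic subinterval of $\{0,\dots,d-1\}$, and let $z$ be a node of length $\min I$ with $C_z\neq\emptyset$. The associated *window* $W$ consists of the nodes that extend $z$ and have length in $I$. Every node of $R$ lies in $\lambda+1$ windows. On $W$ we have $w_C=(|C_z|/|C|)\,w_{C_z}$.

Put $\beta=U/(K\lambda^2)$, and let $\mathcal E_W$ be the event $w_{C_z}(S^\circ\cap R\cap W)>\beta$. We claim that
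$$\mathbb E\big[\mathbf 1_{\mathcal E_W}\,w_{C_z}(S^\circ\cap R\cap W)\big]\le\frac{2\theta}{\lambda^2}\,w_{C_z}(R\cap W). \tag{4}$$
Suppose not. Let $P$ consist of the $x\in R\cap W$ with $\Pr(\mathcal E_W\text{ and }x\in S^\circ)\ge\theta/\lambda^2$. By (3), $w_{C_z}(P)>w_{C_z}(R\cap W)/\lambda^2$. Lemma 3(b) gives $D\subseteq C_z$ with $\operatorname{br}(D)\subseteq P$ and $s(D)\ge w_{C_z}(P)>0$. Thus $1\le s(D)\le\operatorname{rk}_C(R)\le10m$. By Markov's inequality,
$$\Pr(\mathcal E_W)\le\theta\, w_{C_z}(R\cap W)/\beta\le\Lambda\theta\, s(D)/U .$$
So $(D,\mathcal E_W)$ is a dense spot for $S^\circ$. This contradiction proves (4).

Obtain $S_1$ from $S^\circ\cap R$ by deleting every window $W$ for which $\mathcal E_W$ occurs. By (3) and (4),
$$\mathbb E\,w_C(S_1)\ge\Big(\frac14-\frac{2(\lambda+1)}{\lambda^2}\Big)\theta\, w_C(R)\ge\frac{\theta\, w_C(R)}8 .$$
Every window now satisfies $w_{C_z}(S_1\cap W)\le\beta$. Every final segment of $\{0,\dots,d-1\}$ is a disjoint union of at most $\lambda$ dyadic intervals. Averaging over the windows of each such interval gives $w_{C_y}(S_1)\le\lambda\beta$ for every string $y$ with $C_y\ne\emptyset$.

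Let $a(x)$ be the amount that the leaves of $C_x$ pay, in $C$, on the proper prefixes of $x$ lying in $S_1$. Exchanging the order of summation,
$$\sum_{x\in S_1}w_C(x)a(x)=\sum_{y\in S_1}\sum_{b\in\{0,1\}}\frac{|C_{yb}|}{|C|}\log\frac{|C_y|}{|C_{yb}|}\cdot w_{C_{yb}}(S_1)\le\lambda\beta\, w_C(S_1).$$
Hence the $2\lambda\beta$-truncation $S'$ of $S_1$ retains at least half of its weight. By Lemma 3(c), the rank of $S'$ is at most $2\lambda\beta+\lambda+1$. This is at most $U/K$, because $U/K>\lambda^4$. ∎

**Lemma 10.** *Let $C\subseteq A^\circ$, let $G$ be a nonempty finite set, and let $q\ge1$. For each $g\in G$, let $R_g\subseteq\operatorname{br}(C)$ satisfy $\operatorname{rk}_C(R_g)\le10m$ and $w_C(R_g)\ge\lambda^2q$. Then there is a set $Y$ of at most $d$ rungs on $C$ such that, for uniform $g\in G$,*
$$\mathbb E_g\Big[\lambda\rho'\operatorname{val}(Y[R_g])-|Y[R_g]|\Big]\ge q. \tag{5}$$

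*Proof.* Choose $g$ independently of $S^\circ$, and let $S'\subseteq S^\circ\cap R_g$ be given by Lemma 9. Put $r(x)=\Pr(x\in R_g)$ and $p(x)=\Pr(x\in S')$. Then $p(x)\le\theta r(x)$, and
$$\sum_xw_C(x)p(x)\ge\frac\theta{16}\sum_xw_C(x)r(x),\qquad \sum_xw_C(x)r(x)\ge\lambda^2q .$$
It follows that the nodes with $p(x)\ge\theta r(x)/32$ contribute at least $\lambda^2q/32$ to the last sum. The nodes with $r(x)\le1/d$ contribute at most $1$. Divide $(1/d,1]$ into $\lambda$ dyadic ranges. For one of them, $(\tau/2,\tau]$, the set
$$P=\{x:\ \tau/2<r(x)\le\tau,\ \ p(x)\ge\theta r(x)/32\}$$
satisfies $\tau w_C(P)\ge(\lambda^2q/32-1)/\lambda\ge q$. By Lemma 3(b), choose $D\subseteq C$ with $\operatorname{br}(D)\subseteq P$ and $\tau s(D)\ge q$.

Apply the induction hypothesis for $(i-1,j)$ to $D$ and $S'$, with parameter $\theta\tau/64$. Together with (C2), it gives a set $Y$ of rungs on $D$ with
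$$|Y|\le\lceil s(D)\rceil\le\min(d,2s(D)),\qquad \rho'\,\mathbb E\,\ell(Y[S'])\ge\theta\tau s(D)/64 .$$
Since $S'\subseteq S^\circ\cap R_g$, we get $\rho'\,\mathbb E_g\operatorname{val}(Y[R_g])\ge\tau s(D)/64$. Also $\mathbb E_g|Y[R_g]|\le2\tau s(D)$. So the left side of (5) is at least $(\lambda/64-2)\tau s(D)\ge q$. ∎

### Step 4. Amortizing the cost of clustering

Call a $(p,q)$-split of $F$ *balanced* if $p,q\ge m$ and $p+q\ge s(F)-m/10$.

**Lemma 11.** *Let $F\subseteq A^\circ$ have $s(F)\ge m/10$ and no balanced split. Then there is a nonempty $F'\subsetneq F$ with the following property at rate $\lambda^6\rho'$. Whenever a set of rungs on $F'$ certifies a number $\sigma$, some set of rungs on $F$ certifies $\sigma+s(F)-s(F')$.*

*Proof.* We apply Section 3 with $F$ in place of $A$. Put $n=n(F)$ and $L=L(F)$, and let $X$ be a set of $n$ nodes witnessing the definition of $n(F)$. Choose $B_0\subseteq F$ containing exactly $\lceil2^{-\Gamma n}|F|\rceil$ leaves with each pattern on $X$.

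We work in rounds. We maintain a set $B\subseteq B_0$, a set $Z$ with $X\subseteq Z\subseteq\operatorname{br}(F)$, and sets $Y_1,Y_2,\dots$ of rungs on $F$. Each $Y_a$ comes with a bit $b_a$ and a number $\delta_a\ge1$. With $\Delta=\sum_a\delta_a$, the invariants are as follows.

- **(I1)** $|B|\ge2^{-\Delta}|B_0|$.
- **(I2)** $Y_a$ certifies $\delta_a$ at rate $\lambda^4\rho'$.
- **(I3)** Every rung of $Y_a$ is $\prec_{b_a}$ every rung of a later $Y_{a'}$, and every rung on any $Z$-cell of $B$.

Initially $B=B_0$, $Z=X$, and there are no sets $Y_a$. Enlarging $Z$ or shrinking $B$ preserves (I3). We perform rounds as long as $\Delta\le n/100$. Since $n\le d$, there is at least one round and there are at most $d$.

**Start of a round.** Add to $Z$ a net for $B$ of size at most $2d^{10}$. Then $|Z|<d^{12}$ and $|B|\ge2^{-\Gamma(n+1)}|F|$, so Section 3 applies.

If $n\ge\lambda^2$, call a leaf *mixed* if it takes each value on at least $n/4$ nodes of $X$. By Hoeffding's inequality and (I1), the fraction of $B$ that is not mixed is at most $2e^{-n/8}2^{n/100}\le1/100$. If $n<\lambda^2$, call every leaf mixed.

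At least half of the pairs in $B^2$ are typical with both leaves mixed, and this set of pairs is symmetric. Apply Lemma 7 to them with $t=m$. By (2), its alternative (a) would be a balanced split, so (b) holds. Thus at least a quarter of all pairs are typical, have both leaves mixed, and satisfy $\alpha_b(g,f)\le\alpha_b(f,g)\le2m$ for some $b$.

By pigeonholing, there are a mixed leaf $f$, a bit $b$, an integer $u\ge0$, and $G\subseteq B$ with $|G|\ge d^{-2}|B|$ such that, for every $g\in G$,
$$(f,g)\text{ is typical},\qquad \alpha_b(g,f)\le\alpha_b(f,g)\le2m,\qquad u\le\alpha_b(f,g)<u+1. \tag{6}$$
In the first two cases below we discard all the $Y_a$ and finish at once.

**Case 1: $u\le\lambda^2$ and $n<\lambda^2$.** Take any $g\in G$. By (T1) and (2),
$$\alpha_{1-b}(f,g)\ge s(F)-L-\lambda^2-1\ge1.$$
Lemma 4 gives $F'\subsetneq F$ with $s(F)-s(F')\le L+\lambda^2+\lambda+2\le\lambda^4$, and a rung stackable with all rungs on $F'$. This rung has value at least $1/4$, so it certifies $\lambda^4$ at rate $\lambda^6\rho'$. The lemma follows from (C1).

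**Case 2: $u\le\lambda^2$ and $n\ge\lambda^2$.** Let $X'=X\cap f^{-1}(b)$, so that $|X'|\ge n/4$. We have $|G|\ge2^{-n/50}|B_0|$, and all patterns on $X'$ are equally frequent in $B_0$. Hence $G$ takes at least $2^{|X'|-n/50}\ge2^{0.9|X'|}$ patterns on $X'$. By the Sauer–Shelah lemma, $G$ shatters $r\ge n/16$ nodes of $X'$.

Let $Y$ be a ladder with these nodes and with leaves $g_1,\dots,g_r\in G$. By (6) and Lemma 3(b), there is $F'\subseteq C_f$ with $\operatorname{br}(F')\subseteq\bigcap_ag_a^{-1}(1-b)$ and
$$s(F)-s(F')\le L+r(\lambda^2+1)\le\lambda^3r .$$
All leaves of $C_f$ agree with $f$ on $X$. Therefore $F'\ne F$, and every rung of $Y$ is $\prec_b$ every rung on $F'$. Since $\operatorname{val}(Y)\ge r/4$, the set $Y$ certifies $\lambda^3r$ at rate $\lambda^6\rho'$. The lemma follows from (C1).

**Case 3: $u\ge\lambda^2+1$.** For $g\in G$, let $R_g$ be the $5m$-truncation of $g^{-1}(b)$ in $C_f$. By Lemma 3(c), its rank in $C_f$ is at most $10m$.

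Fewer than a $d^{-2}$ fraction of the leaves of $C_f$ pay more than $5m$ on $g^{-1}(b)$. Otherwise we would have $s(F)>5m$, and Lemma 6 with $p=5m$ and
$$q=\alpha_{1-b}(g,f)-1\ge s(F)-L-2m-1$$
would give a balanced split. Truncation does not affect the payments of the other leaves. Hence $w_{C_f}(R_g)\ge u-1$.

Apply Lemma 10 with $C=C_f$ and $q=(u-1)/\lambda^2\ge1$ to obtain $Y$. We now discard some members of $G$.

1. Discard $g$ if some leaf used by $Y$ disagrees with $f$ somewhere on $\pi(g)$. By the net property, this discards at most $d\cdot d^{-8}|B|\le d^{-5}|G|$ leaves.
2. Group the remaining $g$ by the set $Y^*=Y[R_g]$. Discard every group with fewer than $d^{-5-|Y^*|}|G|$ members. This discards at most $\sum_a\binom da d^{-5-a}|G|\le3d^{-5}|G|$ leaves.

The expression inside the expectation in (5) is at most $\lambda\rho'd\le d^3$. So the discarded leaves contribute at most $4d^{-2}\le q/2$ to that expectation. Some remaining group $G^*$, with common set $Y^*$, therefore satisfies
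$$\lambda\rho'\operatorname{val}(Y^*)\ge|Y^*|+q/2,\qquad |G^*|\ge d^{-7-|Y^*|}|B|. \tag{7}$$

Let $P$ be the set of nodes at which all leaves used by $Y$ have value $1-b$. For $g\in G^*$ we have $\pi(g)\setminus P\subseteq f^{-1}(b)$. By (T3) and (6),
$$c_{C_g}(g,P^c)\le100(u+1).$$
Apply Lemma 3(a) separately in each cell that meets $G^*$, and let $B'\subseteq G^*$ be the union of the resulting sets. Every $Z$-cell of $B'$ branches only in $P$, and
$$\log\frac{|B|}{|B'|}\le100(u+1)+(7+|Y^*|)\lambda\le\delta,\qquad\text{where }\ \delta=\lambda^3\big(|Y^*|+q/2\big).$$

Append $Y^*$ to the list, with bit $b$ and number $\delta$, and replace $B$ by $B'$. Invariant (I1) follows from the last display, and (I2) follows from (7).

For (I3), note that $Y^*$ consists of rungs on the old cell $C_f$, so the earlier sets are correctly related to it. Every $g\in B'$ has value $b$ at the nodes of $Y^*$, since these nodes lie in $R_g$. Every leaf used by $Y^*$ has value $1-b$ on $P$. So (I3) also holds for $Y^*$. This completes the round.

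**End of the process.** Suppose Case 3 occurs in every round. At the end $\Delta>n/100$ and $\Delta\ge1$, so $n+1\le101\Delta$. By (T1) in the last round, the final set $B$ has at most $2^L$ cells.

Let $F'$ be its largest cell, with one leaf removed if that cell is all of $F$. Then
$$s(F)-s(F')\le\Gamma n+\Delta+L+1\le\lambda^2\Delta .$$
By (I2), each $Y_a$ certifies $\lambda^2\delta_a$ at rate $\lambda^6\rho'$. Given a set of rungs on $F'$, add the sets $Y_a$ to it in reverse order. By (I3) and (C1), this increases the certified number by $\lambda^2\Delta$. ∎

### Step 5. Conclusion

Define the increasing, 1-Lipschitz function
$$\varphi(\sigma)=\frac{\sigma+\min(\sigma,m)}2-\frac m{10}.$$
We claim that every nonempty $F\subseteq A^\circ$ carries a set of rungs certifying $\varphi(s(F))$ at rate $\lambda^6\rho'$. The proof is by induction on $|F|$.

If $s(F)\le m/10$, the empty set works.

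If $F$ has a balanced split, apply induction to its first part. By (C2), we may use at most $d$ rungs there. Then apply induction to the resulting second part. By (C1), the union certifies
$$\frac{s(F)-m/10}{2}+m-\frac m5\ \ge\ \varphi(s(F)).$$

In the remaining case, apply Lemma 11 and induction to $F'$. This gives a set certifying $\varphi(s(F'))+s(F)-s(F')\ge\varphi(s(F))$, and the claim follows.

Finally, (3) gives $\varphi(s(A^\circ))\ge s/8-m/10\ge s/10$. So some set of rungs on $A$ certifies $s$ at rate $10\lambda^6\rho'\le\rho_{i,j}$. Replacing $S^\circ$ by the larger set $S$ can only increase its value. This proves Proposition 8, and hence Theorem 1. ∎

## 5. Consequences

**Corollary 12.** *If $d^*=\operatorname{Ldim}(\mathcal H^*)$, then $\operatorname{Ldim}(\mathcal H)\le2^{(1+o(1))d^*}$ as $d^*\to\infty$.*

*Proof.* Threshold dimension is invariant under duality, so the lower bound of Hodges gives $\operatorname{tdim}(\mathcal H)<2^{d^*+1}$. Apply Theorem 1. ∎

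This replaces the base $9$ of [HL] by $2$. The base is optimal, as the class of all functions on $2^{d^*}$ points shows.

The dimensions of a graph are those of its class of neighborhoods. Let $\varepsilon(k)$ be the supremum of all $\varepsilon$ such that every sufficiently large $N$-vertex graph of threshold dimension at most $k$ has a clique or independent set of size $N^\varepsilon$. Malliaris and Shelah [MS] proved $\varepsilon(k)\ge2^{-O(k)}$.

**Corollary 13.** $k^{-1-o(1)}\le\varepsilon(k)\le O(1/k)$.

*Proof.* For the lower bound we use the standard tree argument [MS, Bh]. Put a vertex at the root, split the other vertices into its neighbors and non-neighbors, and recurse. If the resulting tree has $t$ levels, a longest branch contains a clique or independent set of size at least $t/2$.

A class of Littlestone dimension $D$ realizes at most $\sum_{c\le D}\binom ac\le(a+1)^D$ branches of any decision tree of depth $a$ [Bh]. The vertices on level $a$ realize distinct branches, so $N\le t^{D+1}$. Thus $t\ge N^{1/(D+1)}$, and $D\le k^{1+o(1)}$ by Theorem 1.

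For the upper bound, let $r=\lfloor k/2\rfloor\ge4$. With high probability, the random graph $G(N,N^{-3/r})$ contains no $K_{r,r}$ and has independence number $O(N^{3/r}\log N)$. A graph without $K_{r,r}$ has clique number and threshold dimension less than $2r$. Hence $\varepsilon(k)\le3/r$. ∎

Theorem 1 can be substituted into any bound stated in terms of Littlestone dimension. For example, Coregliano and Jeronimo [CJ] show that large graphs of Littlestone dimension at most $D$ have stable regular equipartitions into excellent sets with $(1+o(1))\epsilon^{-D-1}$ parts, as $\epsilon\to0$. For graphs of threshold dimension $k$, the exponent becomes $k^{1+o(1)}$, where Hodges' bound gives $2^{O(k)}$.

## References

- [AFN] N. Alon, E. Fischer, I. Newman. Efficient testing of bipartite graphs for forbidden induced subgraphs. *SIAM J. Comput.* 37 (2007).
- [ALMM] N. Alon, R. Livni, M. Malliaris, S. Moran. Private PAC learning implies finite Littlestone dimension. STOC 2019.
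- [Bh] S. Bhaskar. Thicket density. *J. Symbolic Logic* 86 (2021).
- [CJ] L. N. Coregliano, F. G. Jeronimo. Stable regularity lemmas: efficient algorithms and essentially tight Littlestone bounds. arXiv:2609.25127.
- [CT] G. Conant, C. Terry. Encoding orders and trees in real-valued functions. arXiv:2607.21761.
- [HL] P. Hatami, C. Lalov. Littlestone dimension and its dual. arXiv:2611.26721.
- [Ho] W. Hodges. Encoding orders and trees in binary relations. *Mathematika* 28 (1981).
- [HW] D. Haussler, E. Welzl. ε-nets and simplex range queries. *Discrete Comput. Geom.* 2 (1987).
- [Li] N. Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. *Machine Learning* 2 (1988).
- [LS] L. Lovász, B. Szegedy. Regularity partitions and the topology of graphons. In *An Irregular Mind*, Springer, 2010.
- [MM] M. Malliaris, S. Moran. Model theory and agnostic online learning via excellent sets. *Trans. Amer. Math. Soc.* (2024). arXiv:2108.05569.
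- [MS] M. Malliaris, S. Shelah. Regularity lemmas for stable graphs. *Trans. Amer. Math. Soc.* 366 (2014).
- [Sa] N. Sauer. On the density of families of sets. *J. Combin. Theory Ser. A* 13 (1972).
- [Sh] S. Shelah. *Classification Theory and the Number of Nonisomorphic Models*, 2nd ed. North-Holland, 1990.
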